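\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\discussion}{\subsubsection*}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\pcl}{\operatorname{pcl}}
\newcommand{\tv}{\subseteq_{TV}}
\newcommand{\rest}{\restriction}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bW}{\mathbf W}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\ch}{\bar{\mathfrak M}}

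\begin{document}
\title{Categoricity With One Weak Diamond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shelah proved that a sentence of $L_{\omega_1,\omega}$ which is categorical in every $\aleph_n$ is categorical in every uncountable cardinal, provided that $2^{\aleph_n}<2^{\aleph_{n+1}}$ for all $n$. We show that the first of these inequalities is enough. If $2^{\aleph_0}<2^{\aleph_1}$, then an $\aleph_1$-categorical sentence with few models in each $\aleph_n$ has a model, and only one, in every uncountable cardinality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Without compactness, a class of models may stop at some cardinality. A central idea of classification theory is that having few models can replace compactness. The basic instance is the theorem of Shelah \cite{sh87}. If $2^{\aleph_n}<2^{\aleph_{n+1}}$ for all $n$, then a sentence of $L_{\omega_1,\omega}$ which is categorical in $\aleph_1,\aleph_2,\dots$ has arbitrarily large models, and is categorical in all uncountable cardinals. Finitely many $\aleph_n$ do not suffice \cite{hs}.

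The theory of good frames carries this method to abstract elementary classes; see Shelah \cite{shh}, Jarden and Shelah \cite{js}, and Shelah and Vasey \cite{sv}. In these arguments every step from a cardinal to its successor uses another inequality $2^\lambda<2^{\lambda^+}$, that is, another weak diamond. It is natural to ask whether the dividing line really depends on the cardinal arithmetic at all these places. We show that, in the original setting, nothing is needed beyond the first place.

\begin{theorem}\label{main}
Assume $2^{\aleph_0}<2^{\aleph_1}$. Let $\psi\in L_{\omega_1,\omega}$ be categorical in $\aleph_1$. Then one of the following holds.
\begin{enumerate}
\item $\psi$ has exactly one model in each uncountable cardinality.
\item For some $n\geq 2$, $\psi$ is categorical in $\aleph_1,\dots,\aleph_{n-1}$, and
\[I(\aleph_n,\psi)\geq\min\{2^{\aleph_n},(2^{\aleph_0})^{+\omega}\}.\]
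\end{enumerate}
\end{theorem}

Here $I(\lambda,\psi)$ is the number of models of cardinality $\lambda$, up to isomorphism. No model above $\aleph_1$ is assumed to exist. In particular Shelah's categoricity theorem follows from the continuum hypothesis alone, even if $2^{\aleph_1}=2^{\aleph_n}$ for all $n\geq1$. For $\omega$-stable classes it is enough that $2^{\aleph_0}<2^{\aleph_2}$ (Corollary \ref{stablecor}). This covers the Proper Forcing Axiom.

We do not remove the last inequality. We also do not treat arbitrary good frames, since our proof uses isolated types and a notion of dimension.

\subsection{The required knowledge}
The reader should know atomic and constructible models, pregeometries, and elementary submodels of $H(\chi)$. Beyond this we quote only Fact \ref{facts}. Neither excellence nor frames are used.

\subsection{The assumptions}
Each hypothesis stays in force until the end of Section \ref{sec:non}. Cardinal arithmetic is used only in Fact \ref{facts}(2) and in Section \ref{sec:non}.

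\subsection{Notations}
Vocabularies are countable. The letters $a,b,d,e$ denote finite tuples. We write $X\tv Y$ if $X\subseteq Y$ and every formula over $X$ with a solution in $Y$ has a solution in $X$. In that case a formula which isolates a type over $X$ isolates one over $Y$. The letters $\fA,\fM,\fN$ denote elementary submodels of a large $H(\chi)$, equipped with a well-ordering and with constants for the objects we have fixed.

\section{Atomic classes}

Let $T$ be a complete countable theory with an uncountable atomic model, and let $K$ be its class of atomic models. We work in a sufficiently saturated and homogeneous model $\fC$ of $T$. A set is \emph{atomic} if its finite tuples have isolated types. Every countable atomic set is contained in a countable atomic model.

For atomic $A$, let $S_{at}(A)$ be the set of types over $A$ of the tuples $a$ for which $A\cup a$ is atomic. The class $K$ is \emph{$\omega$-stable} if $S_{at}(M)$ is countable for countable $M\in K$.

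For an atomic tuple $ab$, write $a\in\pcl(b)$ if $a$ belongs to every atomic model $M\supseteq b$ for which $M\cup a$ is atomic. This depends only on the type of $ab$. It defines a finitary closure operator on each atomic set.

\begin{fact}\label{facts}\mbox{}
\begin{enumerate}
\item (Keisler, Shelah; see \cite[Chapters 5 and 6]{ba}.) If $\psi\in L_{\omega_1,\omega}$ is categorical in $\aleph_1$, then there is a class $K$ as above with $I(\lambda,K)=I(\lambda,\psi)$ for all uncountable $\lambda$.
\item (\cite{sh87}; see also \cite{ba}.) If $2^{\aleph_0}<2^{\aleph_1}$ and $K$ is categorical in $\aleph_1$, then $K$ is $\omega$-stable.
\item (\cite{bls}.) If $I(\aleph_1,K)<2^{\aleph_1}$, then there is a complete formula $\varphi(x,c)$ whose solutions are not in $\pcl(c)$, and which satisfies exchange: if $aa'b$ is atomic, $c\subseteq b$, $\varphi(a,c)$ holds and $a'\in\pcl(ba)\setminus\pcl(b)$, then $a\in\pcl(ba')$.
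\end{enumerate}
\end{fact}

The next proposition will be applied to two different theories.

\begin{proposition}\label{prime}
Suppose $K$ is $\omega$-stable, $M\preceq N$ are countable models in $K$, and $B\subseteq N$. Suppose $M\cup B_0\tv M\cup B$ for every finite $B_0\subseteq B$. Then some $N'\preceq N$ contains $M\cup B$ and is atomic over it.
\end{proposition}

\begin{proof}
Let $A$ be a countable atomic set. If a consistent formula over $A$ has no isolated completion, we can build a binary tree of complete formulas whose parameters exhaust $A$ along each branch. Then $S_{at}(A)$ is uncountable. So isolated types are dense over the union of a countable model and a finite set, whenever that union is atomic.

List $B$ as $b_0,b_1,\dots$. Let $M_0=M$, and let $M_{l+1}\preceq N$ be constructible over $M_l\cup\{b_l\}$. By induction, using the assumption on $B$ and the transitivity of isolation, $M_l$ is atomic over $M\cup\{b_i:i<l\}$. So it is atomic over $M\cup B$. Take $N'=\bigcup_lM_l$.
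\end{proof}

\begin{hypothesis}\label{h1}
$K$ is $\omega$-stable and categorical in $\aleph_1$.
\end{hypothesis}

\begin{proposition}\label{delta}
There is a formula $\Delta(x,c)$ as in Fact \ref{facts}(3) with the following properties.
\begin{enumerate}
\item For atomic $b\supseteq c$, all solutions $a\notin\pcl(b)$ with $ab$ atomic have the same type over $b$.
\item If $M\preceq N$ are distinct models in $K$ and $c\subseteq M$, then $\Delta(x,c)$ has a solution in $N\setminus M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a complete formula \emph{large} if its solutions are not in the $\pcl$ of its parameters. By homogeneity, a large formula over a finite subset of a countable $M\in K$ has a large extension over any bigger finite subset. If every large extension of $\varphi$ had two incompatible large extensions, we would get $2^{\aleph_0}$ types in $S_{at}(M)$. This gives $\Delta$ with (1).

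If (2) fails, it fails for a countable pair. An $\omega_1$-chain of copies of this pair over $c$ gives a model of cardinality $\aleph_1$ in which $\Delta(x,c)$ has only countably many solutions. By bookkeeping there is also a model of cardinality $\aleph_1$ in which every large formula has uncountably many solutions. This contradicts categoricity.
\end{proof}

Fix a countable $M_*\in K$ containing $c$. From now on a \emph{model} is an atomic elementary submodel of $\fC$ which contains $M_*$. Isomorphisms fix $M_*$, and isolating formulas may have parameters in $M_*$.

Let $D$ be the set of solutions of $\Delta(x,c)$. In any atomic set containing $M_*$, the operator $Y\mapsto D\cap\pcl(M_*\cup Y)$ is a pregeometry. The words \emph{independent} and \emph{basis} refer to it, and ``independent over $X$'' means independent over $D\cap X$. By Proposition \ref{delta}(1), every bijection between independent sets is elementary over $M_*$.

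\begin{proposition}\label{basic}\mbox{}
\begin{enumerate}
\item (Minimality.) If $M\preceq N$ and $M$ contains a basis of $N$, then $M=N$. So an uncountable model has the cardinality of its basis.
\item Let $B$ be independent and $A\subseteq B$. A finite subset of $B\setminus A$ can be mapped elementarily into $M_*$, over any given finite subset of $M_*\cup A$.
\item Let $M\preceq N$ be countable, with bases $A\subseteq B$. Then $N$ is atomic over $M\cup B$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The set $D\cap M$ is closed, so it equals $D\cap N$. Apply Proposition \ref{delta}(2).

(2) Let $b\supseteq c$ contain the given elements of $M_*$. Choose the images in $D\cap M_*$, each outside the $\pcl$ of $b$ and the previous ones. Apply Proposition \ref{delta}(1).

(3) For $M=M_*$ use (1), (2) and Proposition \ref{prime}. In general, each $a\subseteq M$ then satisfies a formula which isolates its type over $M_*\cup A$, hence over $M_*\cup B$. So a map as in (2) which fixes the parameters of this formula stays elementary when we add the identity on $a$. Thus $M\cup B_0\tv M\cup B$ for finite $B_0\subseteq B$, and Proposition \ref{prime} applies again.
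\end{proof}

\section{Cubes and their types}

\discussion{Discussion} A cube is an independent system of models in the sense of the pregeometry. We regard it as a single structure, namely a model with several distinguished submodels. In low dimensions this structure is again atomic.

\begin{definition}\label{cube}
Let $I$ be a finite set, whose members we call \emph{directions}.
\begin{enumerate}
\item A \emph{cube} is a family $\bN=\langle N_u:u\subseteq I\rangle$ of models, increasing with $u$, which has an \emph{adapted basis}. This is an independent set $B$, partitioned into infinite \emph{regions} $B_u$ for $u\subseteq I$, such that $\bigcup_{v\subseteq u}B_v$ is a basis of $N_u$.
\item The $N_u$ are the \emph{faces}, $N=N_I$ is the \emph{top}, and $P_i=N_{I\setminus\{i\}}$ is the \emph{facet} in direction $i$.
\item A \emph{crown} consists of models $N_u$ for $u\subsetneq I$ and a partitioned set $B$ as in (1), including the region $B_I$, such that $C=M_*\cup B\cup\bigcup_{u\subsetneq I}N_u$ is atomic. We denote the crown by $C$ too. A \emph{completion} is a model containing $C$ with basis $B$. We regard it as a cube.
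\item A \emph{$\lambda$-cube} or \emph{$\lambda$-crown} is one whose regions all have cardinality $\lambda$.
\item $K$ is \emph{$k$-good} if every completion of an $\aleph_0$-crown $C$ with $k$ directions is atomic over $C$.
\end{enumerate}
\end{definition}

By Proposition \ref{basic}(3), $K$ is $0$-good and $1$-good.

Write $N_{<u}=\bigcup_{v\subsetneq u}N_v$. In a cube, $D\cap N_u$ is independent from $\bigcup_{v\not\supseteq u}N_v$ over $N_{<u}$. So any choice of a basis $B_u$ of $N_u$ over $N_{<u}$, for each $u$, gives an adapted basis.

We write $\bM\leq\bN$ if, for each $u$, we have $M_u\subseteq N_u$ and $D\cap M_u$ is independent from $N_{<u}$ over $M_{<u}$. Equivalently, some (or every) adapted basis of $\bM$ extends, region by region, to one of $\bN$. This relation is transitive, and it is preserved by unions of chains.

For $S\subseteq I$, the \emph{reduct} $\bN^S=\langle N_{u\cup S}:u\subseteq I\setminus S\rangle$ forgets the directions in $S$. We write $\bN^j$ for $\bN^{\{j\}}$. The faces inside $P_j$ form a cube $\bP_j\leq\bN^j$. Conversely, suppose $\bM\leq\bN$ and $\bN$ has infinitely many new basis elements in every region. We call this a \emph{full} extension. Then $(\bM,\bN)$ is a cube with one more direction, in which the facet is $\bM$ and the reduct is $\bN$.

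\begin{hypothesis}\label{h2}
$n\geq2$, and $K$ is $k$-good for every $k<n$.
\end{hypothesis}

\subsection{Constructions}
Consider a countable cube with fewer than $n$ directions, or a countable crown with at most $n$ directions, with basis $B$. List its faces so that smaller faces come first. Then list the elements of each face in order type $\omega$. We call the terms of the resulting list \emph{entries}. An element occurs once for each face containing it.

\begin{proposition}\label{constr}
Each entry $a$ from $N_u$ satisfies a formula $\varphi_a$ which isolates its type over $M_*$, $B$ and all earlier entries. The parameters of $\varphi_a$ can be taken from $M_*$, from $B\cap N_u$, and from the earlier entries of the faces $N_v$ with $v\subseteq u$.
\end{proposition}

A set of entries is \emph{closed} if with each $a$ it contains the entries used in $\varphi_a$. By K\"onig's lemma, a finite set of entries lies in a finite closed set.

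\begin{proof}
We use induction along the faces. Let $C_u$ be the crown of $N_u$. Let $Y$ be the union of $M_*$, $B$ and the earlier faces. Since $N_u$ is atomic over $C_u$, it suffices to show that $C_u\tv Y$.

Take a finite closed set of earlier entries, together with a finite subset of $M_*\cup B$ containing the other parameters of their formulas. We map all this elementarily into $C_u$. Fix the elements of $M_*\cup(B\cap N_u)$, and send the other basis elements into $M_*$ by Proposition \ref{basic}(2). Now go through the entries in order. Let $a$ come from $N_v$. If $v\subseteq u$, fix $a$. Otherwise send $a$ to a solution in $N_{u\cap v}$ of the image of $\varphi_a$. The parameters of that image lie in $N_{u\cap v}$, and $u\cap v\neq u$. The resulting map is elementary and fixes everything taken from $C_u$.
\end{proof}

\begin{proposition}[the extension of maps]\label{ext}
Let $\bN,\bN'$ be two such cubes, or two such crowns, with the same directions. Let $\pi:B\to B'$ be a bijection which preserves regions. Let $h$ be a face-preserving map on a closed set of entries of $\bN$, such that each $h(a)$ satisfies the image of $\varphi_a$ under $h\cup\pi$. Then $h\cup\pi$ extends to an elementary map which sends each $N_u$ onto $N'_u$.
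\end{proposition}

\begin{proof}
Go through the entries in order. Where $h$ is not defined, choose a solution of the image of $\varphi_a$ in the corresponding face. The map is elementary by Proposition \ref{constr}, and it is onto by minimality.
\end{proof}

In particular $\bN$ and $\bN'$ are isomorphic. By listing the faces of $\bP_j$ first, we can also extend any isomorphism $\bP_j\to\bP'_j$ which agrees with $\pi$.

\subsection{Types}
In this subsection all cubes have fewer than $n$ directions.

\begin{proposition}\label{fix}
Let $\bM\leq\bN$ be countable, with adapted bases $A\subseteq B$, and let $a\subseteq M$. There is a finite $A_0\subseteq A$ such that every region-preserving bijection $A\to B$ which fixes $A_0$ extends to an isomorphism $\bM\to\bN$ which fixes $a$.
\end{proposition}

\begin{proof}
Take a finite closed set of entries of $\bM$ containing $a$. Let $A_0$ consist of the basis elements in their formulas. Apply Proposition \ref{ext} with $h$ the identity.
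\end{proof}

\begin{definition}
For a cube $\bN$ of any cardinality, $\tp_\bN(a)$ is the isomorphism type of $(\bM,a)$, where $\bM\leq\bN$ is countable and contains $a$.
\end{definition}

The countable subcubes form a directed family. So Proposition \ref{fix} shows that this is well defined, and that $\leq$ preserves types.

For a fixed set of directions there is one countable cube, and the types are the orbits of its automorphism group. Expand it by predicates for the faces and for these orbits, and let $T^*$ be the theory of the expansion. The countable cubes are then the countable atomic models of $T^*$. Among them $\leq$ is the same as elementary inclusion, because independence of a tuple over $N_{<u}$ depends only on its type. Isolation \emph{in a cube} refers to $T^*$.

\begin{proposition}\label{types}
Let $\bN$ be countable, with adapted basis $B$. Let $\bM,\bM'\leq\bN$ have the adapted bases $B\cap M$ and $B\cap M'$.
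\begin{enumerate}
\item In $\bN$ we have $M\cup B_0\tv M\cup B$ for every finite $B_0\subseteq B$.
\item Let $h:\bM\to\bM'$ be an isomorphism with $h[B\cap M]=B\cap M'$. Let $\pi:B\setminus M\to B\setminus M'$ be a region-preserving bijection. Then $h\cup\pi$ preserves $\tp_\bN$.
\item Let $S$ be a set of directions, and $U=\bigcup_{i\in S}P_i$. For every $a$ there is a finite $d\subseteq U\cup B$ with the following property. If $\tp_{\bN^S}(a'd)=\tp_{\bN^S}(ad)$, then an automorphism of $\bN$ over $U\cup B$ sends $a$ to $a'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a\subseteq M$, and take $A_0$ from Proposition \ref{fix}. For a tuple $b$ of distinct elements of $B\setminus A_0$, the type $\tp_\bN(ab)$ depends only on their regions. So $b$ may be replaced by unused elements of $B\cap M$. This gives (1). It also gives (2): make this replacement, apply $h$, and then replace the images by $\pi(b)$.

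For (3), list first the faces $N_u$ with $S\not\subseteq u$. Their union is $U$, and the remaining faces are those of $\bN^S$. Take a finite closed set $X$ of entries containing $a$. Let $d$ consist of the entries of $X$ from the first faces, and the basis elements in the formulas of $X$. Suppose an automorphism $g$ of $\bN^S$ sends $ad$ to $a'd$. Apply Proposition \ref{ext} to the identity on $B$ and on the first faces, together with $g\rest X$.
\end{proof}

\subsection{Uncountable cubes}\label{sec:res}
Let $C$ be a $\lambda$-crown with fewer than $n$ directions, where $\lambda>\aleph_0$. A \emph{resolution} is an increasing continuous sequence $\langle\fN_\alpha:\alpha<\lambda\rangle$ with
\[C\in\fN_0,\quad \fN_\alpha\in\fN_{\alpha+1},\quad |\fN_{\alpha+1}|=|\fN_\alpha|<\lambda,\quad \alpha\cup|\fN_\alpha|\subseteq\fN_\alpha.\]
If $\lambda=\aleph_j$, we require $|\fN_\alpha|=\aleph_{j-1}$. Resolutions of cubes are defined in the same way. Each $C_\alpha=C\cap\fN_\alpha$ is a crown, and $C_\alpha\tv C$.

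Any completion of a crown with fewer than $n$ directions is atomic over that crown. To see this, intersect with a countable elementary submodel and use $\tv$. Hence, if $X_\alpha$ is any completion of $C_\alpha$, then $X_\alpha\cup C$ is atomic. So $X_\alpha\cup C_{\alpha+1}$ is an $|\fN_\alpha|$-crown with one more direction, in which the facet is $X_\alpha$. We call it the \emph{step crown} at $\alpha$.

A completion $X_{\alpha+1}$ of the step crown also completes $C_{\alpha+1}$. Taking unions at limits, we get a completion of $C$. \emph{The completions of the step crowns can be chosen freely.}

\begin{proposition}\label{transfer}\mbox{}
\begin{enumerate}
\item If $j+k\leq n$, every $\aleph_j$-crown with $k$ directions has a completion.
\item $K$ is categorical in $\aleph_j$ for $1\leq j<n$.
\item If $K$ is $k$-good for all $k$, then it has exactly one model in each uncountable cardinality.
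\end{enumerate}
\end{proposition}

\begin{proof}
(1) A countable crown lies in a countable model. This model completes the crown obtained by enlarging the top region, and the two crowns are isomorphic. For $j>0$ use induction and the step crowns.

(2) We show by induction on $j$ that, if $j+k<n$, the top $N$ of an $\aleph_j$-cube with $k$ directions is constructible over its crown $C$. For $j=0$ this is goodness. For $j>0$ take a resolution of the cube and put $X_\alpha=N\cap\fN_\alpha$. By induction $X_0$ is constructible over $C_0$, and $X_{\alpha+1}$ is constructible over $X_\alpha\cup C_{\alpha+1}$. Since $X_\alpha\in\fN_{\alpha+1}$, we have $X_\alpha\cup C_{\alpha+1}\tv X_\alpha\cup C$. So the constructions can be concatenated.

Now take $k=0$. A bijection between bases of two models of cardinality $\aleph_j$ extends to an elementary embedding. By minimality it is onto. Finally, every atomic model of $T$ contains a copy of $M_*$.

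(3) Run both inductions on all cardinals, for all $k$ simultaneously.
\end{proof}

\section{Stability of cubes implies goodness}\label{sec:stab}

Let $\bZ$ be a countable cube with $n-1$ directions. We say that \emph{the $(n-1)$-cubes are stable} if $S_{at}(\bZ)$, computed in $T^*$, is countable.

\begin{theorem}[the goodness theorem]\label{good}
If the $(n-1)$-cubes are stable, then $K$ is $n$-good.
\end{theorem}

\discussion{The plan of the proof} Stability gives isolation when the elements of one facet are parameters and the other facets are only predicates. Goodness asks for isolation when the elements of all the facets are parameters. We convert the facets one at a time. To convert $P_j$, we place inside it a copy $e^0$ of the given tuple $e$. This copy recognizes which tuples of a smaller facet $Q$ look alike to $e$. An automorphism then carries the result from $Q$ to all of $P_j$.

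\begin{proof}
For a nonempty set $S$ of directions, write $U_S=\bigcup_{i\in S}P_i$. We prove the following by induction on $|S|$.
\begin{itemize}
\item[$(*)_S$] If $\bN$ is a countable cube with $n$ directions and adapted basis $B$, then $\bN^S$ is atomic over $U_S\cup B$.
\end{itemize}
For $|S|=1$ this follows from Proposition \ref{prime} for $T^*$, Proposition \ref{types}(1) and minimality.

Assume $(*)_S$, and let $j\notin S$ and $U=U_S$. Write $\equiv_j$ for equality of types in $\bN^j$, and $\equiv$ for equality of types in $\bN^{S\cup\{j\}}$. Fix $e\subseteq N$. By $(*)_{\{j\}}$, a formula $\theta(z,b_0,x)$ of $\bN^j$ isolates the type of $e$ over $P_j\cup B$. Here $b_0\subseteq P_j$ and $x\subseteq B\setminus P_j$.

\medskip\noindent\emph{Step a: the copy of $e$.} By Proposition \ref{fix} there is an isomorphism $f:\bN^j\to\bP_j$ which fixes $b_0$ and maps $B$ onto $B\cap P_j$. Put
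\[\bQ=f[\bP_j],\qquad e^0=f(e),\qquad x^0=f(x).\]
Then $\bN_Q=(\bQ,\bN^j)$ is a cube with $n$ directions and adapted basis $B$. Its facet in direction $j$ is $Q$, and its other facets are the $P_i$.

Let $\pi$ be the permutation of $B$ which interchanges $x$ and $x^0$. By Proposition \ref{types}(2), $\mathrm{id}_Q\cup\pi$ preserves types in $\bN^j$. Also $\theta(e^0,b_0,x^0)$ holds. So for every solution $e'$ of $\theta(z,b_0,x)$,
\begin{equation}\label{copy}
(e',b,y)\equiv_j(e^0,b,\pi(y))\qquad\text{for all }b\subseteq Q,\ y\subseteq B.
\end{equation}

\medskip\noindent\emph{Step b: the isolating parameters.} There is a finite $d\subseteq U\cup P_j\cup B$ such that $e'd\equiv ed$ implies:
\begin{enumerate}
\item[(i)] $\theta(e',b_0,x)$;
\item[(ii)] $e'e^0$ and $ee^0$ have the same type over $U\cup B$ in $(\bN_Q)^S$.
\end{enumerate}
For (i), apply Proposition \ref{types}(3) to the cube $\bN^j$, the set $S$ and the tuple $eb_0$. For (ii), use $(*)_S$ for $\bN_Q$ to find $d_1\subseteq U\cup B$ over which the type of $ee^0$ is isolated. Then apply Proposition \ref{types}(3) to the cube $(\bN_Q)^S$, the set $\{j\}$ and the tuple $ee^0d_1$. Let $d$ contain $b_0$, $e^0$, $d_1$ and the two tuples so obtained.

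\medskip\noindent\emph{Step c: if $e'd\equiv ed$, then $e'\equiv e$ over $U\cup Q\cup B$.} Let $b\subseteq Q$, $a\subseteq U$ and $y\subseteq B$. By Proposition \ref{types}(3) for $\bN^j$ and $S$, there is a finite $t\subseteq U\cup B$ such that $e^0b't\equiv e^0bt$ implies $e^0b'\equiv e^0b$ over $U\cup B$.

By (ii), an automorphism of $(\bN_Q)^S$ sends $e$ to $e'$ and fixes $e^0,t,a,y$. It sends $b$ to some $b'\subseteq Q$. So
\[e'b'ay\equiv ebay,\qquad\text{and}\qquad e^0b'\equiv e^0b\ \text{ over }U\cup B.\]
Consider the following property of a quadruple $(z,b,b',w)$:
\[zba'w\equiv zb'a'w\quad\text{for every finite }a'\subseteq U.\]
It is preserved by the automorphisms of $\bN^j$, since they preserve $U$. It holds for $(e^0,b,b',\pi(y))$. By (i) and \eqref{copy}, it holds for $(e',b,b',y)$. Therefore
\[e'bay\equiv e'b'ay\equiv ebay.\]

\medskip\noindent\emph{Step d: moving $Q$.} Let $b\subseteq P_j$, and let $d_0=d\cap P_j$. We find an automorphism $g$ of $\bN^j$ with
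\begin{equation}\label{move}
g[B]=B,\qquad g(e)=e,\qquad g(d_0)\subseteq Q,\qquad b\subseteq g[Q].
\end{equation}
Put $A=B\cap P_j$. Applying $f$ to $(*)_{\{j\}}$, we see that $\bP_j$ is atomic over $Q\cup A$. Let $\sigma(z,b_1,y)$ isolate the type of $d_0$ there, where $b_0\subseteq b_1\subseteq Q$ and $y\subseteq A\setminus Q$.

By Proposition \ref{fix}, take an isomorphism $f':\bN^j\to\bP_j$ which fixes $bb_1$ and maps $B$ onto $A$. Put $\bQ'=f'[\bP_j]$, so $b\subseteq Q'$. The bijection $f'\rest B$ is arbitrary outside a finite set. So we can arrange that $(A\cap Q)\setminus Q'$ is infinite in every region.

Take also an isomorphism $\bQ\to\bP_j$ which fixes $b_1$ and maps $A\cap Q$ onto $A$, and compose it with $f'$. This gives an isomorphism $\bQ\to\bQ'$ fixing $b_1$. Add a region-preserving bijection $A\setminus Q\to A\setminus Q'$ which sends $y$ to some $y'\subseteq Q$. By Proposition \ref{types}(2), the union preserves types.

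The formula $\sigma(z,b_1,y')$ has its parameters in $Q$, so it has a solution in $Q$. Send $d_0$ to this solution. By atomicity and minimality the map extends to an automorphism $h$ of $\bP_j$. In the same way $h\cup\mathrm{id}_{B\setminus A}$ preserves types and extends to an automorphism $g$ of $\bN^j$. It fixes the parameters of $\theta$, so we can require $g(e)=e$. This proves \eqref{move}.

\medskip\noindent\emph{Step e: the conclusion.} Suppose $e'd\equiv ed$, and let $b\subseteq P_j$. Take $g$ from Step d. Since $g(d)\subseteq U\cup Q\cup B$, Step c gives $e'g(d)\equiv eg(d)$. So $g^{-1}(e')d\equiv ed$. By Step c again, $g^{-1}(e')\equiv e$ over $U\cup Q\cup B$. Applying $g$, we get $e'\equiv e$ over $U\cup b\cup B$. As $b$ was arbitrary, $(*)_{S\cup\{j\}}$ follows.

\medskip
Finally let $S$ be the set of all directions. Given $e$, take $d$ in the crown over which its type in $\bN^S$ is isolated. By Proposition \ref{basic}(3), a formula $\varphi$ of $T$ isolates the type of $ed$ over $M_*\cup B$. If $\varphi(e',d)$ holds in $N$, then an automorphism of $N$ sends $ed$ to $e'd$. So $e$ and $e'$ have the same type over the crown. Thus $\varphi(z,d)$ isolates that type.
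\end{proof}

\section{Derived patterns}

\begin{hypothesis}\label{h3}
$K$ is not $n$-good. We fix $m$ with $1\leq m\leq n$, and put $J=\{1,\dots,n\}\setminus\{m\}$.
\end{hypothesis}

\discussion{Discussion} By Theorem \ref{good} there are uncountably many types over a countable cube with directions $J$. We will store information by realizing or omitting such types. An isomorphism between large models will carry a cube of our construction only into a larger cube. So we need a strong form of omission, which survives this enlargement.

\medskip
In this section cubes have directions $J$, unless we say otherwise. Let $\mathcal T$ be the countable set of their types of finite tuples, represented as orbits in one countable cube. Fix a countable $\fA\preceq H(\chi)$ containing that cube. Let $\mathcal F$ be the set of functions $\mathcal T\to\mathcal T$ which belong to $\fA$. It is countable and closed under composition.

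\begin{definition}\mbox{}
\begin{enumerate}
\item A \emph{pattern} on a countable set $X$ is a function $q:X^{<\omega}\to\mathcal T$.
\item It is \emph{derived in} $\bN$, where $X\subseteq N$, if there are $a\subseteq N$ and $F\in\mathcal F$ with $q(b)=F(\tp_\bN(ab))$ for all $b\in X^{<\omega}$.
\item For cubes with any directions, $\bM\leq\bN$ is an \emph{enlargement in direction $i$} if $M_u=N_u$ whenever $i\notin u$.
\end{enumerate}
\end{definition}

A derived pattern stays derived in every $\leq$-extension. For enlargements the converse holds.

\begin{proposition}[the enlargement proposition]\label{enl}
Let $\bM\leq\bN$ be an enlargement. If a pattern on a subset of $M$ is derived in $\bN$, then it is derived in $\bM$.
\end{proposition}

\begin{proof}
By passing to a countable elementary submodel, we may assume that both cubes are countable. Let $i$ be the direction. The cube $\bN^i$ has a full extension, since it is isomorphic to a facet of $\bN$. Using it to enlarge $\bN$ further, we may assume that $\bN^i$ is a full extension of $\bM^i$.

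Now $(\bM^i,\bN^i)$ is a cube with $n-1$ directions. Apply Proposition \ref{ext} to it, listing the faces of $\bM^i$ first. This shows that the pair $(\bM,\bN)$ is unique up to isomorphism. So we may assume that it belongs to $\fA$.

Let $a\subseteq N$, and take a finite closed set of entries containing $a$. Let $d$ list the elements of $M$ which occur in this set or in its formulas. By Proposition \ref{ext}, every automorphism of $\bM$ fixing $d$ extends to an automorphism of $\bN$ which fixes $a$ and the new basis elements. So for $b\subseteq M$, the type $\tp_\bN(ab)$ is a function of $\tp_\bM(db)$. This function is definable from members of $\fA$, so it extends to a member of $\mathcal F$. Now compose.
\end{proof}

\begin{proposition}[the omitting proposition]\label{omit}
Let $\bZ$ be countable. Let $\mathcal Q$ be a countable set of patterns on subsets of $Z$, none of which is derived in $\bZ$. There are a countable full extension $\bZ'$ and a pattern $q$ on $Z$ such that:
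\begin{enumerate}
\item no member of $\mathcal Q$ is derived in $\bZ'$;
\item $q$ is derived in $\bZ'$ but not in $\bZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Gamma\in\fA$ be a nonempty set of types of tuples $(y,d)$, where $y$ has a fixed length. Call $\Gamma$ \emph{extendible} if, whenever $r\in\Gamma$ and $s$ is a type of $(d,d')$ agreeing with $r$ on $d$, some member of $\Gamma$ extends both $r$ and $s$.

\medskip\noindent\emph{Step a: one generic extension.} Let $\Gamma$ be extendible. We find a countable $\bZ'\geq\bZ$ satisfying (1), and a tuple $y$ in it with $\tp(y,d)\in\Gamma$ for cofinally many $d\subseteq Z$.

Take countably many variables, beginning with $y$. A \emph{condition} is a type $r(x,d)$, where $x$ is a finite tuple of variables containing $y$, and $d\subseteq Z$. We require that $r$ agrees with $\tp_\bZ(d)$ and that its restriction to $(y,d)$ is in $\Gamma$.

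A condition can be extended to any larger $d$. First extend its restriction within $\Gamma$, and then amalgamate with $r$, using the homogeneity of the countable cube. We can also add witnesses for existential formulas. So a sufficiently generic sequence of conditions describes a countable atomic model of $T^*$ extending $\bZ$, each of whose elements is named by a variable.

It remains to meet the requirements for (1). Fix $p\in\mathcal Q$, $F\in\mathcal F$, a condition $r(x,d)$, and a tuple $x'$ of its variables. We need an extension $r'$ and a tuple $b$ with $F(r'\rest x'b)\neq p(b)$. Suppose there is none. For each type $s$ of a tuple $(d,b)$ agreeing with $r$ on $d$, choose a type $r_s$ extending $r$ and $s$ whose restriction to $(y,d,b)$ is in $\Gamma$. This choice can be made in $\fA$. So $F'(s)=F(r_s\rest x'b)$ extends to a member of $\mathcal F$. By our supposition, $p(b)=F'(\tp_\bZ(db))$ for all $b$. Hence $p$ is derived in $\bZ$, a contradiction.

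\medskip\noindent\emph{Step b: the new pattern.} By Theorem \ref{good}, $S_{at}(\bZ)$ contains uncountably many types in some finite tuple $y$ of variables. Let $\Gamma$ consist of the types $r(y,d)$ with uncountably many extensions in $S_{at}(\bZ)$. By homogeneity this depends only on $r$, so $\Gamma\in\fA$. It is extendible, and each of its members has two incompatible extensions in $\Gamma$ over a common tuple.

So in Step a we can also arrange that $q(b)=\tp(y,b)$ differs from each of the countably many patterns on $Z$ derived in $\bZ$. This gives (2).

\medskip\noindent\emph{Step c: fullness.} For $u\subseteq J$, let $\Gamma_u$ consist of the types $\tp_\bN(y,d)$ such that $\bM\leq\bN$ are countable, $d\subseteq M$, and $y\in D\cap N_u$ is independent over $M_u\cup N_{<u}$. It is nonempty, since there is a cube with $n$ directions. It is extendible by the homogeneity of $\bM$.

Step a with $\Gamma_u$ adds a new basis element to the region $u$. After Step b, repeat this $\omega$ times, treating each $u$ infinitely often, and take the union. Clause (1) is preserved, because a derivation uses only one finite tuple.
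\end{proof}

\section{Germs of patterns}

\discussion{Discussion} The weak diamond which we use is at $\aleph_m$. So we need Proposition \ref{omit} for cubes of cardinality $\aleph_{m-1}$. We obtain it in ZFC, by applying the countable case at every step of an iterated resolution. From now on, the direction added by a resolution of length $\omega_j$ is called $j$.

\begin{definition}
Let $0\leq j<m$.
\begin{enumerate}
\item A \emph{$j$-chain over $x$} is a sequence $\ch=(\fM_j,\dots,\fM_1)$ such that $|\fM_i|=\aleph_{i-1}$, $\omega_{i-1}\subseteq\fM_i$, $x\in\fM_i$, and $\fM_l\in\fM_i$ for $l>i$. The $0$-chain is the empty sequence.
\item Let $\bX$ be an $\aleph_j$-cube with directions $\{j+1,\dots,n\}\setminus\{m\}$, and let $\ch$ be a $j$-chain over $\bX$. Then $\bX[\ch]$ is the cube with directions $J$ whose face at $u\cup w$, for $w\subseteq\{1,\dots,j\}$, is
\[X_u\cap\bigcap\{\fM_i:1\leq i\leq j,\ i\notin w\}.\]
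\item A \emph{germ} on $X$ is a function $q$ on $\omega_j\times\dots\times\omega_1$ whose values are patterns on subsets of $X$. We write $q[\ch]$ for $q(\fM_j\cap\omega_j,\dots,\fM_1\cap\omega_1)$.
\item $\bX$ \emph{shows} $q$ if there is $x$ such that $q[\ch]$ is derived in $\bX[\ch]$ for every $j$-chain over $x$. It \emph{hides} $q$ if there is $x$ such that this happens for no $j$-chain over $x$.
\end{enumerate}
\end{definition}

Parameters $x$ are always understood to include the objects under discussion. To see that $\bX[\ch]$ is a cube, take an adapted basis belonging to all the $\fM_i$. Intersect successively with $\fM_j,\dots,\fM_1$, noting that each intersection belongs to the later submodels. The same argument shows that $\bX\mapsto\bX[\ch]$ preserves $\leq$ and enlargements. So a germ which is shown stays shown in extensions. By Proposition \ref{enl}, a hidden germ stays hidden in enlargements. No germ is both shown and hidden.

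\begin{proposition}\label{lift}
Let $j<m$, and let $C$ be an $\aleph_j$-crown with directions $\{j+1,\dots,n\}$. Let $\bZ$ be its facet in direction $m$, and let $\mathcal Q$ be a set of at most $\aleph_j$ germs on $Z$. There are a completion of $C$, a germ $q$ on $Z$ and a parameter $x$ with the following property. Let $\bX$ be the reduct of the completion which forgets $m$. Then for every $j$-chain $\ch$ over $x$:
\begin{enumerate}
\item $q[\ch]$ is derived in $\bX[\ch]$ but not in $\bZ[\ch]$;
\item if $p\in\mathcal Q$ belongs to each $\fM_i$, and $p[\ch]$ is derived in $\bX[\ch]$, then it is derived in $\bZ[\ch]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $j$. For $j=0$, apply Proposition \ref{omit} to the members of $\mathcal Q$ which are not derived in $\bZ$. By Proposition \ref{ext}, the crown of $(\bZ,\bZ')$ is isomorphic to $C$ over $Z$. Move $Z'$ by an automorphism of $\fC$ extending this isomorphism.

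Let $j>0$. Take a resolution of $C$ with $\mathcal Q\in\fN_0$, and any completion $X_0$ of $C_0$. At step $\alpha$ consider the germs $p(\alpha,\cdot)$ for $p\in\mathcal Q\cap\fN_\alpha$. There are at most $\aleph_{j-1}$ of them, and they are germs on $Z\cap\fN_{\alpha+1}$. Apply the induction hypothesis to them and to the step crown. We get a completion $X_{\alpha+1}$, cubes $\bZ^\alpha\leq\bX^\alpha$, a germ $q^\alpha$ and a parameter $x_\alpha$. Put $X=\bigcup_\alpha X_\alpha$ and $q(\alpha,\cdot)=q^\alpha$. Let $x$ code the whole construction.

Let $\ch$ be a $j$-chain over $x$. Put $\alpha=\fM_j\cap\omega_j$ and $\ch'=(\fM_{j-1},\dots,\fM_1)$. Then $\ch'$ is a chain over $x_\alpha$. We have $X\cap\fM_j=X_\alpha$, and $\fM_j$ and $\fN_\alpha$ have the same intersections with $C$ and with $\mathcal Q$. It follows that
\[\bX^\alpha[\ch']\leq\bX[\ch]\qquad\text{and}\qquad\bZ^\alpha[\ch']\leq\bZ[\ch]\]
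are enlargements in direction $j$. So (1) and (2) follow from the induction hypothesis and Proposition \ref{enl}.
\end{proof}

\begin{proposition}[continuity]\label{cont}
Let $\delta<\omega_m$ be a limit ordinal. Let $\langle\bX_\gamma:\gamma\leq\delta\rangle$ be an increasing continuous sequence of $\aleph_{m-1}$-cubes with directions $\{m+1,\dots,n\}$. If a germ on $X_0$ is hidden by $\bX_\gamma$ for each $\gamma<\delta$, then it is hidden by $\bX_\delta$.
\end{proposition}

\begin{proof}
Let $x$ code the sequence, an increasing sequence of adapted bases, and witnesses $x_\gamma$ for the hiding. Let $\ch$ be an $(m-1)$-chain over $x$. Put $\Gamma_m=\delta$, and $\Gamma_i=\Gamma_{i+1}\cap\fM_i$ for $1\leq i<m$. Let $\bY_i$ have the faces
\[\bigcup_{\gamma\in\Gamma_i}X_{\gamma,u}\cap\bigcap\{\fM_l:1\leq l<m,\ l\notin w\}.\]
Each $\gamma\in\Gamma_i$ belongs to $\fM_l$ for $l\geq i$, and $\Gamma_i$ belongs to $\fM_l$ for $l<i$. So each of these faces is a model, spanned by the basis elements it contains. Thus
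\[\bY_1\leq\dots\leq\bY_m=\bX_\delta[\ch]\]
are cubes. Since $\Gamma_{i+1}\in\fM_i$, an element of $\fM_i$ which lies in $X_{\gamma,u}$ for some $\gamma\in\Gamma_{i+1}$ does so for some $\gamma\in\Gamma_i$. So $\bY_i\leq\bY_{i+1}$ is an enlargement in direction $i$.

Suppose the value of the germ at $\ch$ is derived in $\bY_m$. By Proposition \ref{enl} it is derived in $\bY_1$, and hence in $\bX_\gamma[\ch]$ for some $\gamma\in\Gamma_1$. But $\ch$ is a chain over $x_\gamma$, a contradiction.
\end{proof}

\section{Non-goodness implies non-structure}\label{sec:non}

\discussion{The plan} We code each $\eta\in{}^{\omega_m}2$ in a cube of cardinality $\aleph_m$, so that the code survives enlargements. A counting argument then gives a cube which escapes any short list of cubes. Passing from $\aleph_m$ up to $\aleph_n$ involves only enlargements, so it needs no further cardinal arithmetic.

\begin{definition}
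An $\aleph_j$-cube $\bY$ \emph{captures} an $\aleph_j$-cube $\bX$ if there are an isomorphism $f$ and a finite sequence of enlargements of $\aleph_j$-cubes
\[f[\bX]=\bW_0\leq\bW_1\leq\dots\leq\bW_r=\bY.\]
\end{definition}

\begin{theorem}[the escape theorem]\label{escape}
Let $\mu=\aleph_{m-1}$, and let $\kappa\geq\aleph_n$ satisfy $\kappa^\mu<2^{\aleph_m}$. Let $m\leq j\leq n$, and let $\mathcal Y$ be a set of at most $\kappa$ many $\aleph_j$-cubes with directions $\{j+1,\dots,n\}$. Then every $\aleph_j$-crown $C$ with these directions has a completion which is captured by no member of $\mathcal Y$.
\end{theorem}

\begin{proof}
We use induction on $j$. Fix a resolution of $C$, and one of each $\bY\in\mathcal Y$. Write $\bY_\gamma$ for the resulting subcubes.

\medskip\noindent\emph{Case a: $j=m$.} For $\nu\in{}^{<\omega_m}2$ we choose a completion $\bX^\nu$ of $C_{\lg(\nu)}$ and a germ $q^\nu$ on $X^\nu$. The cubes are increasing and continuous along branches. For $\delta<\lg(\nu)$ we require:
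\begin{equation}\label{code}
\bX^\nu\text{ shows }q^{\nu\rest\delta}\text{ if }\nu(\delta)=1,\text{ and hides it if }\nu(\delta)=0.
\end{equation}
The root exists by Proposition \ref{transfer}(1). At limits use Proposition \ref{cont}. Given $\bX^\nu$, apply Proposition \ref{lift} to the step crown and to
\[\mathcal Q=\{q^{\nu\rest\delta}:\nu(\delta)=0\}.\]
This gives $\bX^{\nu^\frown1}$ and a germ $q^\nu$ which it shows and which $\bX^\nu$ hides. Apply the proposition again, with $\mathcal Q\cup\{q^\nu\}$, to get $\bX^{\nu^\frown0}$.

Each $\eta\in{}^{\omega_m}2$ now gives a completion $\bX^\eta$ of $C$. Suppose that each $\bX^\eta$ is captured by some $\bY^\eta\in\mathcal Y$, through an isomorphism $f_\eta$. Call
\[R(\eta,\delta)=(\eta\rest\delta,\ f_\eta\rest X^{\eta\rest\delta})\]
the \emph{record} of $\eta$ at $\delta$.

We claim that $\bY^\eta$ and $R(\eta,\delta)$ determine $\eta(\delta)$. Intersect the capturing sequence with the members of a resolution containing it. This shows that, for a club of $\gamma$, the cube $\bY^\eta_\gamma$ is obtained from $f_\eta[\bX^{\eta\rest\gamma}]$ by enlargements. So by \eqref{code}, $\eta(\delta)=1$ if and only if $\bY^\eta_\gamma$ shows $f_\eta(q^{\eta\rest\delta})$ for a club of $\gamma$. This germ is determined by the record, which proves the claim.

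We now count, following Devlin and Shelah \cite{ds}. Fix an enumeration of the top of each member of $\mathcal Y$ in order type $\omega_m$. Then the $\mu$-sequences of records can be coded, in one fixed way, by members of ${}^\mu2$. Given $\eta$, define $\eta_{k,\xi}$ for $k<\omega$ and $\xi<\mu$ as follows. Let $\eta_{0,\xi}=\eta$. Choose the $\eta_{k+1,\xi}$ so that, for each limit $\delta<\omega_m$,
\[\langle\eta_{k+1,\xi}(\delta):\xi<\mu\rangle\quad\text{codes}\quad\langle R(\eta_{k,\xi},\delta+\omega):\xi<\mu\rangle.\]
Suppose we know all the cubes $\bY^{\eta_{k,\xi}}$. By the claim, the records of all the $\eta_{k,\xi}$ at a limit $\delta$ determine all the values $\eta_{k,\xi}(\delta)$. These determine all the records at $\delta+\omega$. At limits of limit ordinals, records are unions of earlier ones. So $\eta$ is determined by these $\mu$ cubes and by the records at $\omega$. Hence
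\[2^{\aleph_m}\leq\kappa^\mu\cdot2^\mu=\kappa^\mu,\]
a contradiction.

\medskip\noindent\emph{Case b: $j>m$.} Let $\mathcal Y'$ consist of the cubes $(\bY_\alpha,\bY_\gamma)$ for $\bY\in\mathcal Y$ and $\alpha<\gamma<\omega_j$. These are $\aleph_{j-1}$-cubes with directions $\{j,\dots,n\}$, and $|\mathcal Y'|\leq\kappa$. Build a completion $\bX=\bigcup_\alpha\bX_\alpha$ of $C$ as in Section \ref{sec:res}. By the induction hypothesis, we can do this so that no step $(\bX_\alpha,\bX_{\alpha+1})$ is captured by a member of $\mathcal Y'$.

Suppose $\bY\in\mathcal Y$ captures $\bX$, through $f$ and $\bW_0,\dots,\bW_r$. Take a resolution containing all these objects, and write $\bW_{l,\alpha}$ for the resulting subcubes. Choose $\alpha<\gamma$ in the club of those $\beta$ with $\bW_{0,\beta}=f[\bX_\beta]$ and $\bW_{r,\beta}=\bY_\beta$. Then
\[f[(\bX_\alpha,\bX_{\alpha+1})]\leq(\bW_{0,\alpha},\bW_{0,\gamma})\leq\dots\leq(\bW_{r,\alpha},\bW_{r,\gamma})=(\bY_\alpha,\bY_\gamma).\]
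The first link is an enlargement in direction $j$. Each other link is an enlargement in the same direction as the corresponding link $\bW_l\leq\bW_{l+1}$. So a step is captured by a member of $\mathcal Y'$, a contradiction.
\end{proof}

\section{Conclusions}

We now drop the standing hypotheses.

\begin{theorem}\label{final}
Let $K$ be an $\omega$-stable atomic class which is categorical in $\aleph_1$.
\begin{enumerate}
\item If $K$ is $k$-good for all $k$, then it has exactly one model in each uncountable cardinality.
\item Otherwise let $n$ be least such that $K$ is not $n$-good. Then $n\geq2$, and $K$ is categorical in $\aleph_1,\dots,\aleph_{n-1}$. If $2^{\aleph_0}<2^{\aleph_n}$, and $m$ is least with $2^{\aleph_m}=2^{\aleph_n}$, then
\[I(\aleph_n,K)^{\aleph_{m-1}}=2^{\aleph_n}.\]
In particular $I(\aleph_n,K)\geq\min\{2^{\aleph_n},(2^{\aleph_{m-1}})^{+\omega}\}$.
\end{enumerate}
\end{theorem}

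\begin{proof}
The statements on categoricity are Proposition \ref{transfer}. For the rest, note that $1\leq m\leq n$. Put $\mu=\aleph_{m-1}$ and $\kappa=I(\aleph_n,K)\cdot\aleph_n^{\aleph_0}$. Up to isomorphism over $M_*$, there are at most $\kappa$ models of cardinality $\aleph_n$. Let $\mathcal Y$ be a set of representatives, viewed as cubes without directions.

If $B$ is an independent set of cardinality $\aleph_n$, then $M_*\cup B$ is a crown. It has a completion by Proposition \ref{transfer}(1), so $\kappa\geq\aleph_n$. Every completion is isomorphic to a member of $\mathcal Y$, and so is captured. By Theorem \ref{escape}, $\kappa^\mu\geq2^{\aleph_m}=2^{\aleph_n}$.

By Hausdorff's formula, $\aleph_n^\mu=\aleph_n\cdot2^\mu<2^{\aleph_n}$. Hence $I(\aleph_n,K)^\mu=2^{\aleph_n}$. The same formula gives $\lambda^\mu\leq\lambda\cdot2^\mu$ for every $\lambda<(2^\mu)^{+\omega}$. This proves the last assertion.
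\end{proof}

\begin{corollary}\label{stablecor}
Assume $2^{\aleph_0}<2^{\aleph_2}$; for example, assume $2^{\aleph_0}\leq\aleph_2$. Then the dichotomy of Theorem \ref{main} holds for every $\omega$-stable atomic class which is categorical in $\aleph_1$.
\end{corollary}

\begin{proof}
In Theorem \ref{final}(2) we have $n\geq2$, so $2^{\aleph_0}<2^{\aleph_n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Fact \ref{facts}(1) we may replace $\psi$ by an atomic class. By Fact \ref{facts}(2) this class is $\omega$-stable. Apply Corollary \ref{stablecor}.
\end{proof}

\begin{corollary}
Assume $2^{\aleph_0}<2^{\aleph_1}$. Let $\psi\in L_{\omega_1,\omega}$ be categorical in $\aleph_1$, with $I(\aleph_n,\psi)\leq\aleph_n$ for all $n\geq2$. Then $\psi$ has arbitrarily large models and is categorical in every uncountable cardinal. In particular this holds if $\psi$ is categorical in $\aleph_n$ for all $n\geq1$.
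\end{corollary}

\begin{proof}
Alternative (2) of Theorem \ref{main} gives more than $\aleph_n$ models in $\aleph_n$.
\end{proof}

\section{Comparison to \cite{sh87} and \cite{js}}

The notion of goodness, the constructions over independent systems and the induction in Proposition \ref{transfer} come from \cite{sh87}. We proved them again in the form which is convenient when there is a dimension.

The difference lies in the non-structure argument. In \cite{sh87}, and in \cite[Section 4]{js}, information is stored in the choice of an amalgam. To read it back one must know an isomorphism on all sides of the amalgam, and this costs a weak diamond for each direction. Theorem \ref{good} lets us store the information in a type over a single side. The other sides are then predicates, which an isomorphism respects on a club. So only one direction needs a weak diamond, and we may choose which one.

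Several of the ideas have antecedents. Naming a submodel by a predicate goes back, in stability theory, to Poizat \cite{po}. The copying of a tuple by spare basis elements was suggested by the proof in \cite{bh} that quasiminimal pregeometry classes are excellent. Step c in the proof of Theorem \ref{good} is related to delayed uniqueness in \cite[Chapter VII]{shh}. Proposition \ref{omit} adapts the usual argument that an undefinable set stays undefinable in a generic extension.

The closest earlier results known to us concern special classes. The theorem of \cite{bh} holds in ZFC. Mazari-Armida and Vasey \cite{mv} transfer categoricity from $\aleph_1$ for universal classes, assuming $2^{\aleph_0}<2^{\aleph_1}$. In both settings a subset of a model has a canonical closure, and a general atomic class has no such closure. The eventual categoricity theorem of \cite{oa} holds in ZFC, but it starts from categoricity in a sufficiently large cardinal. So it assumes the large models whose existence is at issue here.

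Two questions remain. We do not know whether Theorem \ref{final}(2) gives many models when $2^{\aleph_0}=2^{\aleph_n}$. For $L_{\omega_1,\omega}(Q)$ some hypothesis is necessary, by Shelah's example under Martin's Axiom \cite[Chapter I, Section 6]{shh}. We also do not know whether the lower bound is $2^{\aleph_n}$ when $2^{\aleph_n}>(2^{\aleph_{m-1}})^{+\omega}$.

\end{document}
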